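\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\title{A converse to Ozawa's solidity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Prob}{\operatorname{Prob}}
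\newcommand{\ovt}{\,\overline{\otimes}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that a countable group is biexact if and only if its von Neumann algebra is solid uniformly over all matrix amplifications, a property we call complete solidity. Exactness is not assumed: it is a consequence. The same equivalence holds relative to a family of subgroups, and exactness has a parallel description in terms of limits of amenable subalgebras. The proof turns a failure of biexactness into a sequence of finite expanders inside the group, and these into commuting matrices over the group ring. The group structure is essential, since there are completely solid II$_1$ factors that are not biexact.
\end{abstract}

\maketitle

\section{Introduction}

Ozawa's theorem \cite{Oza04} states that the von Neumann algebra of a biexact group is solid, that is, every diffuse subalgebra has amenable relative commutant. Biexactness, together with its version relative to a family of subgroups \cite[Chapter 15]{BO08}, has since become one of the main tools for studying subalgebras of group von Neumann algebras. Ding and Kunnawalkam Elayavalli \cite{DKE22}, building on \cite{DKEP22}, used it to decompose an arbitrary subalgebra into a properly proximal part and relatively amenable parts when the subgroups are almost malnormal. Ding and Peterson \cite{DP23} extended biexactness to von Neumann algebras and showed that it is a W$^*$-invariant of groups. For recent developments see \cite{KEY26, CTY26}.

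The hypothesis in these structure theorems concerns a boundary of the group, while the conclusion concerns subalgebras. It is natural to ask whether the conclusion gives back the hypothesis. Solid factors which are not biexact were found in \cite{DP23}. For groups, the question was raised in \cite[Section 4.1]{Pet26} and was recently answered in the negative by Wang \cite{Wan26}, who constructed both exact and nonexact counterexamples. We show here that what these examples lack is uniformity in the size of a matrix amplification. Once this uniformity is added to the definition of solidity, Ozawa's theorem becomes an equivalence for all countable groups.

Our tool is a finite obstruction to biexactness. Let $\Gamma\times\Gamma$ act on $\Gamma$ by $gx=g_1xg_2^{-1}$, where $g=(g_1,g_2)$. Given a finite symmetric set $S\subset\Gamma\times\Gamma$ and a finite set $K\subset\Gamma$, put
\[
E(K)=\{(x,g)\in K\times S\mid gx\in K\}.
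\]
For $\xi:K\to\ell^1(\Gamma)_+$ and $i=1,2$ we write
\[
\|\xi\|=\sum_{x\in K}\|\xi(x)\|_1,\qquad
\partial_i\xi=\sum_{(x,g)\in E(K)}\|\xi(gx)-g_i\xi(x)\|_1,
\]
where $\Gamma$ acts on $\ell^1(\Gamma)$ by left translation. Throughout, $\Gamma$ is a countably infinite group and $\cG$ is a nonempty countable family of subgroups of infinite index. A subset of $\Gamma$ is \emph{small} if it is covered by finitely many sets $s\Lambda t$ with $s,t\in\Gamma$ and $\Lambda\in\cG$.

\begin{thm}\label{thm:expander}
Suppose that $\Gamma$ is not biexact relative to $\cG$. Then there are a finite symmetric set $S\subset\Gamma\times\Gamma$ and $\eps>0$ with the following property.
\begin{enumerate}
\item If $\Gamma$ is not exact, then $S\subset\Gamma\times\{e\}$, and for each finite $F\subset\Gamma$ there is a nonempty finite $K\subset\Gamma$ such that $\partial_1\xi\geq\eps\|\xi\|$ for all $\xi:K\to\ell^1(F)_+$.
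\item If $\Gamma$ is exact, then for each small set $Y$ there is a nonempty finite $K\subset\Gamma\setminus Y$ such that $\partial_i\xi\geq\eps\|\xi\|$ for $i=1,2$ and all $\xi:K\to\ell^1(\Gamma)_+$.
\end{enumerate}
\end{thm}

This belongs to the circle of results relating uniform local amenability to property A, due to Brodzki, Niblo, \v{S}pakula, Willett and Wright \cite{BNSWW13}, Sako \cite{Sak14} and Elek \cite{Ele21}, and we use their method of exhaustion and minimax. A closely related criterion for Schreier graphs is \cite[Proposition 2.2]{Wan26}. What matters for us is that the sets in (2) expand for the left and for the right labels separately. Each of the two labelings then defines a nonamenable algebra of matrices over $\C\Gamma$, and the two algebras are conjugate by a unitary that lies far out in the group.

To state the resulting theorem, fix a free ultrafilter $\omega$ on $\mathbb N$ and let $R$ be the hyperfinite II$_1$ factor. For a tracial von Neumann algebra $(M,\tau)$ set
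\[
\cB=R^\omega,\qquad \cP_0=\cB\otimes_{\min}M\ \subset\ \cP=\cB\ovt M\ \subset\ \cM=(R\ovt M)^\omega .
\]
Elements of $\cB\odot M$ should be thought of as sequences of matrices, of unbounded size, with entries in a fixed finite dimensional subspace of $M$. Following \cite{OP10}, we say that a unital C$^*$-subalgebra $C\subset\cP_0$ is \emph{amenable relative to $\cB$} if there is a $C$-central state on $\cB\ovt\B(L^2M)=\langle\cP,e_\cB\rangle$ that agrees with the trace on $\cP_0$.

\begin{defn}\label{def:cs}
We call $M$ \emph{completely solid} if $\{w\}'\cap\cP_0$ is amenable relative to $\cB$ for every unitary $w\in\cM$ with $E_\cP(w)=0$.
\end{defn}

If $R$ is replaced by $\C$, this is the ultrapower form of solidity studied in \cite{Oza10, DP23}. Our main result is the following.

\begin{thm}\label{thm:main}
A countably infinite group $\Gamma$ is biexact if and only if $L\Gamma$ is completely solid.
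\end{thm}

The new implication is the one from complete solidity to biexactness. It says that whenever $\Gamma$ fails to be biexact, for whatever reason, the failure is witnessed by commuting elements of a finite von Neumann algebra. In particular, the solid group factors of \cite{Wan26} are not completely solid.

Theorem \ref{thm:main} is the case $\cG=\{\{e\}\}$ of a relative statement. We say that a unitary $w=(w_n)_n\in\cM$ \emph{escapes} a von Neumann subalgebra $N\subset M$ if
\[
\lim_{n\to\omega}\|(\id\otimes E_N)(xw_ny)\|_2=0\qquad\text{for all }x,y\in M.
\]
We call $M$ \emph{completely solid relative to} a family of subalgebras if $\{w\}'\cap\cP_0$ is amenable relative to $\cB$ for every unitary $w$ that escapes all members of the family.

\begin{thm}\label{thm:relative}
Let $M=L\Gamma$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is biexact relative to $\cG$.
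\item $\cP_0\cap w\cP w^*$ is amenable relative to $\cB$ for every unitary $w\in\cM$ that escapes $L\Lambda$ for all $\Lambda\in\cG$.
\item $L\Gamma$ is completely solid relative to $\{L\Lambda\}_{\Lambda\in\cG}$.
\end{enumerate}
\end{thm}

Conditions (2) and (3) do not mention exactness, although it is part of (1). The reason is that exactness is itself a statement about subalgebras. Roughly, it means that limits of amenable subalgebras stay amenable, uniformly in the matrix size.

\begin{thm}\label{thm:exact}
Let $M=L\Gamma$. Then $\Gamma$ is exact if and only if $\cP_0\cap w\cB w^*$ is amenable relative to $\cB$ for every unitary $w\in\cM$.
\end{thm}

The results of \cite{DKE22} on free products, and those of \cite{CTY26} on relatively hyperbolic groups, use relative biexactness and hence assume that the subgroups are exact. For the uniform form of relative solidity this assumption is necessary.

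\begin{cor}\label{cor:relhyp}
Suppose that $\Gamma$ is a free product of two nontrivial groups $\Lambda_1,\Lambda_2$, or that $\Gamma$ is finitely generated and hyperbolic relative to subgroups $\Lambda_1,\dots,\Lambda_m$ of infinite index. Then $L\Gamma$ is completely solid relative to $\{L\Lambda_i\}_i$ if and only if every $\Lambda_i$ is exact.
\end{cor}

Complete solidity passes to subalgebras, so Theorem \ref{thm:main} also gives a criterion for biexactness in which no boundary appears.

\begin{cor}\label{cor:embed}
If $L\Gamma$ admits a trace preserving embedding into a completely solid von Neumann algebra, then $\Gamma$ is biexact.
\end{cor}

Biexact von Neumann algebras are completely solid (Remark \ref{rem:DP}), so this contains the corresponding result of \cite{DP23} for tracial algebras. It covers strictly more ambient algebras. Indeed, for $q\neq0$ the $q$-Gaussian factor $M_q(\ell^2)$ on infinitely many variables is not biexact \cite{Cas22, DP23}, whereas the following holds.

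\begin{prop}\label{prop:q}
For $-1<q<1$, the factor $M_q(\ell^2)$ is completely solid.
\end{prop}

Thus Theorem \ref{thm:main} does not extend to arbitrary II$_1$ factors. The group enters our proof through the unitaries $\sum_{x\in K}e_{x,x}\otimes u_x$, which are finite pieces of the multiplicative unitary implementing the comultiplication of $L\Gamma$.

\begin{rem}
The implication (1)$\Rightarrow$(2) in Theorem \ref{thm:relative} is an adaptation of Ozawa's argument \cite{Oza04}; compare the ultrapower results in \cite{Oza10, HI16} and \cite[Theorem 6.9]{DP23}. Strong solidity of $M_q(\ell^2)$ was proved in \cite{DP23}. Our proof of Proposition \ref{prop:q} combines a deformation argument in the spirit of \cite{Pop07, DP23} with Kuzmin's theorem \cite{Kuz23}; see \cite{DY26} for a related relative biexactness result.
\end{rem}

The commutants in Definition \ref{def:cs} are taken in the minimal tensor product $\cP_0$. This only makes the converse to Ozawa's theorem stronger. In the other direction we do not know whether the restriction is needed.

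\begin{problem}
Let $\Gamma$ be biexact, $M=L\Gamma$, and let $w\in\cM$ be a unitary with $E_\cP(w)=0$. Is the von Neumann algebra $\{w\}'\cap\cP$ amenable relative to $\cB$ inside $\cP$?
\end{problem}

\section{Preliminaries}

\subsection{Exactness and relative biexactness}

The group $\Gamma$ is exact if and only if, for every finite $S_0\subset\Gamma$ and $\delta>0$, there are a finite set $F\subset\Gamma$ and a map $\eta:\Gamma\to\Prob(F)$ such that
\begin{equation}\label{eq:exact}
\|\eta(sx)-s\eta(x)\|_1\leq\delta\qquad(s\in S_0,\ x\in\Gamma);
\end{equation}
see \cite[Section 5.1]{BO08}.

Small sets are stable under finite unions, two-sided translations and inversion. By B.~H.~Neumann's lemma, $\Gamma$ itself is not small. We fix an increasing sequence of small sets $Y_n=Y_n^{-1}$ such that every small set is contained in some $Y_n$. Let $c_0(\Gamma;\cG)\subset\ell^\infty\Gamma$ be the norm closure of the functions with small support. The group $\Gamma$ is \emph{biexact relative to $\cG$} if it is exact and there is a map $\mu:\Gamma\to\Prob(\Gamma)$ such that
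\begin{equation}\label{eq:biexact}
\big(x\mapsto\|\mu(sxt^{-1})-s\mu(x)\|_1\big)\in c_0(\Gamma;\cG)\qquad(s,t\in\Gamma).
\end{equation}
It is \emph{biexact} if this holds for $\cG=\{\{e\}\}$.

The spectrum $\Delta$ of $\ell^\infty\Gamma/c_0(\Gamma;\cG)$ is the nonempty compact space of ultrafilters on $\Gamma$ that contain no small set. By \cite[Proposition 15.2.3]{BO08}, $\Gamma$ is biexact relative to $\cG$ if and only if the action of $\Gamma\times\Gamma$ on $\Delta$ is topologically amenable. Note that amenability of this action already forces exactness, because $\Delta\neq\emptyset$.

\begin{lem}\label{lem:criterion}
Suppose that for every finite symmetric $S\subset\Gamma\times\Gamma$ and every $\delta>0$ there are a finite set $F$, a small set $Y$ and a map $\mu:\Gamma\setminus Y\to\Prob(F)$ such that $\|\mu(gx)-g_1\mu(x)\|_1\leq\delta$ whenever $g\in S$ and $x,gx\notin Y$. Then $\Gamma$ is biexact relative to $\cG$.
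\end{lem}

\begin{proof}
We may assume that $S$ is invariant under $(s,t)\mapsto(t,s)$ and that $Y=Y^{-1}$. Put $m(x)=\mu(x)\otimes\mu(x^{-1})\in\Prob(F\times F)$. Since $((s,t)x)^{-1}=(t,s)x^{-1}$, we have $\|m(gx)-gm(x)\|_1\leq2\delta$ whenever $g\in S$ and $x,gx\notin Y$. Taking limits along ultrafilters gives a continuous map $\Delta\to\Prob(F\times F)$ that satisfies the same inequality everywhere. Hence the action on $\Delta$ is amenable.
\end{proof}

\subsection{Ultrapowers with coefficients}\label{sec:ultra}

The subalgebras $\cB$ and $M$ of $\cM$ commute and satisfy $\tau(bx)=\tau(b)\tau(x)$, so they generate a copy of $\cP=\cB\ovt M$. For $w=(w_n)_n$ we have $E_\cB(wx)=((\id\otimes\tau)(w_nx))_n$. It follows that a unitary $w$ escapes $\C$ if and only if $E_\cP(w)=0$. In that case $\lim_\omega\|(1\otimes T)w_n\|_2=0$ for every compact operator $T$ on $L^2M$.

Let $M=L\Gamma$, with canonical unitaries $u_s$, and let $P_Y$ be the projection onto $\ell^2(Y)$. Then $w$ escapes $L\Lambda$ for all $\Lambda\in\cG$ if and only if
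\begin{equation}\label{eq:escape}
\lim_{n\to\omega}\|(1\otimes P_Y)w_n\|_2=0\qquad\text{for all small }Y.
\end{equation}
Indeed, $\|(1\otimes P_{s\Lambda t})w_n\|_2=\|(\id\otimes E_{L\Lambda})(u_s^*w_nu_t^*)\|_2$, and $\C\Gamma$ is strongly dense in $M$.

Now let $M\subset\tilde M$ be a tracial inclusion and put $\tilde\cM=(R\ovt\tilde M)^\omega$. We view $L^2\tilde\cM$ as a subspace of the Hilbert space ultrapower of $L^2R\otimes L^2\tilde M$. For $T\in\B(L^2\tilde M)$, let $T^\omega$ be the operator on this ultrapower given by the constant sequence $1\otimes T$. If $\cL\subset L^2\tilde\cM$ is a closed $\cP$-$\cP$-subbimodule, we write $T_\cL$ for the compression of $T^\omega$ to $\cL$. The map $T\mapsto T_\cL$ is u.c.p., it is bimodular over $M$ and over $JMJ$, and its range commutes with the left and right actions of $\cB$. On $M$ and $JMJ$ it gives the left and right actions of $M$ on $\cL$.

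We will use the following diagonal principle. If $\eps_{k,n}\geq0$ and $\lim_{n\to\omega}\eps_{k,n}=0$ for each $k$, then there are $k_n$ with $\lim_\omega k_n=\infty$ and $\lim_\omega\eps_{k_n,n}=0$.

\subsection{Tensor norms}

The next lemma is the step of \cite{Oza04} in which one passes from a dense C$^*$-algebra to the von Neumann algebra.

\begin{lem}\label{lem:min}
Let $M$ be represented normally on a Hilbert space $\cL$, and let $\cN\subset\B(\cL)$ be a von Neumann algebra commuting with $M$. Suppose that $A\subset M$ is a weakly dense unital exact C$^*$-subalgebra and that the map $A\to\cN'$ is nuclear. Then the product map $M\odot\cN\to\B(\cL)$ is continuous for the minimal norm.
\end{lem}

\begin{proof}
Nuclearity gives continuity on $A\odot\cN$. Exact C$^*$-algebras have property C \cite[Theorem 9.3.1]{BO08}, so continuity extends to $M\odot\cN$ by \cite[Lemma 9.2.9]{BO08}.
\end{proof}

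\subsection{$q$-Gaussian algebras}\label{sec:q}

We recall some facts from \cite{BKS97}. For a real Hilbert space $H$, let $\ell(e)$ and $r(e)$, $e\in H$, be the left and right creation operators on the $q$-Fock space $\cF_q(H)$. They satisfy
\begin{equation}\label{eq:qccr}
\ell(e)^*\ell(f)=\langle e,f\rangle+q\,\ell(f)\ell(e)^*.
\end{equation}
The algebra $M_q(H)$ is generated by the operators $s(e)=\ell(e)+\ell(e)^*$. We have $L^2M_q(H)=\cF_q(H)$ and $Js(e)J=r(e)+r(e)^*$. If $\mathsf N$ is the number operator, then by \cite[Lemma 3.1]{Shl04}
\begin{equation}\label{eq:qcomm}
[\ell(e)^*,Js(f)J]=-[\ell(e),Js(f)J]=\langle e,f\rangle q^{\mathsf N}.
\end{equation}
A contraction $T:H\to H'$ induces a trace preserving u.c.p.\ map $\Phi(T):M_q(H)\to M_q(H')$, which acts on Fock space as $\bigoplus_kT^{\otimes k}$. It is a $*$-homomorphism if $T$ is an isometry, and a conditional expectation if $T$ is a projection.

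\begin{lem}\label{lem:toeplitz}
Let $H\subset\tilde H$ with $H=\ell^2$. Then $D={\rm C}^*(\ell(e)\mid e\in H)\subset\B(\cF_q(\tilde H))$ is nuclear.
\end{lem}

\begin{proof}
Let $(e_m)_{m\geq1}$ be the standard basis of $H$ and put $\ell_m=\ell(e_m)$. It is enough to show that ${\rm C}^*(\ell_1,\dots,\ell_d)$ is nuclear for each $d\geq2$.

The subspace $\mathcal V=\bigcap_{m\leq d}\ker\ell_m^*$ is graded. By \eqref{eq:qccr}, the formula $(e_{m_1}\otimes\dots\otimes e_{m_k})\otimes v\mapsto\ell_{m_1}\cdots\ell_{m_k}v$ defines an isometry $\cF_q(\mathbb R^d)\otimes\mathcal V\to\cF_q(\tilde H)$. Its range is graded and reducing for $\ell_1,\dots,\ell_d$. A nonzero homogeneous vector of least degree in the orthogonal complement would belong to $\mathcal V$, so the isometry is onto. Thus ${\rm C}^*(\ell_1,\dots,\ell_d)$ is isomorphic to the corresponding algebra on $\cF_q(\mathbb R^d)$. By \cite{Kuz23} the latter is isomorphic to the Cuntz--Toeplitz algebra, which is nuclear.
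\end{proof}

\section{Complete solidity and boundary maps}

\subsection{First properties}

\begin{lem}\label{lem:hereditary}
If $M$ is completely solid, then $M$ is solid and every von Neumann subalgebra $N\subset M$ is completely solid.
\end{lem}

\begin{proof}
Let $A\subset M$ be diffuse and choose unitaries $w_n\in A$ tending weakly to $0$. Then $w=(1\otimes w_n)_n$ satisfies $E_\cP(w)=0$ and commutes with $A'\cap M$. The state in Definition \ref{def:cs} restricts to an $(A'\cap M)$-central state on $\B(L^2M)$ extending $\tau$. So $A'\cap M$ is amenable.

Next let $w\in(R\ovt N)^\omega$ be a unitary with $E_{\cB\ovt N}(w)=0$. Since $(\id\otimes\tau)(w_nx)=(\id\otimes\tau)(w_nE_N(x))$ for $x\in M$, we have $E_\cP(w)=0$. We therefore get a state $\varphi$ on $\cB\ovt\B(L^2M)$ that is central for $\{w\}'\cap\cP_0$ and tracial on $\cP_0$. As a left $N$-module, $L^2M$ embeds into a multiple of $L^2N$. This gives a normal $N$-bimodular u.c.p.\ map $\psi:\B(L^2N)\to\B(L^2M)$, and $\varphi\circ(\id\otimes\psi)$ is the required state for $N$.
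\end{proof}

\subsection{Constructing relative hypertraces}

All our positive results come from the following proposition, used with $N=M$ or $N=\C$.

\begin{prop}\label{prop:hypertrace}
Let $N\subset M\subset\tilde M$ be tracial von Neumann algebras and let $\cL\subset L^2\tilde\cM$ be a closed $\cP$-$\cP$-subbimodule. Let $\cN\subset\B(\cL)$ be the von Neumann algebra generated by the left action of $\cB$ and the right action of $\cB\ovt N$. Let $M$ act on the left, and assume that the product map $M\odot\cN\to\B(\cL)$ is continuous for the minimal norm. Then for every unitary $w\in\tilde\cM$ that belongs to $\cL$, the algebra $\cP_0\cap w(\cB\ovt N)w^*$ is amenable relative to $\cB$.
\end{prop}

\begin{proof}
By Arveson's theorem, the $*$-homomorphism $M\otimes_{\min}\cN\to\B(\cL)$ extends to a u.c.p.\ map on $\B(L^2M)\ovt\cN$. The algebra $1\otimes\cN$ lies in its multiplicative domain. The left action identifies $\cB$ with a von Neumann subalgebra of $\cN$ that commutes with the right action of $\cB\ovt N$. By restriction we obtain a u.c.p.\ map
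\[
\Theta:\cB\ovt\B(L^2M)\to\B(\cL)
\]
that agrees with the left action on $\cP_0$, and whose range commutes with the right action of $\cB\ovt N$. In particular $\Theta$ is $\cP_0$-bimodular.

Put $\varphi(T)=\langle\Theta(T)w,w\rangle$. For $x\in\cP_0$ we have $\varphi(x)=\tau(w^*xw)=\tau(x)$. If $c=wdw^*\in\cP_0$ with $d\in\cB\ovt N$, then $cw=wd$ and $c^*w=wd^*$. Hence
\[
\varphi(cT)=\langle\Theta(T)w,wd^*\rangle=\langle\Theta(T)(wd),w\rangle=\langle\Theta(T)cw,w\rangle=\varphi(Tc).\qedhere
\]
\end{proof}

\subsection{From biexactness to complete solidity}

\begin{prop}\label{prop:forward}
Let $M=L\Gamma$ and suppose that $\Gamma$ is biexact relative to $\cG$. If a unitary $w\in\cM$ escapes $L\Lambda$ for all $\Lambda\in\cG$, then $\cP_0\cap w\cP w^*$ is amenable relative to $\cB$.
\end{prop}

\begin{proof}
Let $\cL\subset L^2\cM$ be the space of vectors annihilated by $P_Y^\omega$ for all small $Y$. It is closed and invariant under the left and right actions of $\cB$ and $\Gamma$, so it is a $\cP$-$\cP$-subbimodule. It contains $w$ by \eqref{eq:escape}. Define $\cN$ as in Proposition \ref{prop:hypertrace} with $N=M$.

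Take $\mu$ as in \eqref{eq:biexact} and consider the isometry
\[
V:\ell^2\Gamma\to\ell^2\Gamma\otimes\ell^2\Gamma,\qquad
V\delta_x=\sum_{h\in\Gamma}\mu(x)(h)^{1/2}\,\delta_h\otimes\delta_{h^{-1}x}.
\]
Write $\rho_t=Ju_tJ$ and $D_{s,t}=Vu_s\rho_t-(u_s\otimes\rho_t)V$. Then
\[
D_{s,t}\delta_x=\sum_h\big(\mu(sxt^{-1})(h)^{1/2}-\mu(x)(s^{-1}h)^{1/2}\big)\,\delta_h\otimes\delta_{h^{-1}sxt^{-1}}.
\]
These vectors are mutually orthogonal as $x$ varies, and $\|D_{s,t}\delta_x\|^2\leq\|\mu(sxt^{-1})-s\mu(x)\|_1$. So $D_{s,t}^*D_{s,t}\in c_0(\Gamma;\cG)$, and $(D_{s,t}^*D_{s,t})^\omega$ vanishes on $\cL$. By the Cauchy--Schwarz inequality, $(XD_{s,t})_\cL=(D_{s,t}^*X^*)_\cL=0$ for every bounded operator $X:\ell^2\Gamma\otimes\ell^2\Gamma\to\ell^2\Gamma$.

Put $\theta(T)=V^*(T\otimes1)V$ for $T\in\B(\ell^2\Gamma)$. We have
\[
\theta(u_s)-u_s=-V^*D_{s,e},\qquad
[\theta(T),\rho_t]=V^*(T\otimes1)D_{e,t}-D_{e,t^{-1}}^*(T\otimes1)V.
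\]
Thus $T\mapsto\theta(T)_\cL$ is a u.c.p.\ map from $\B(\ell^2\Gamma)$ into $\cN'$ that agrees with the left action on ${\rm C}^*_r\Gamma$. Since $\Gamma$ is exact, the inclusion ${\rm C}^*_r\Gamma\subset\B(\ell^2\Gamma)$ is nuclear, and hence so is the map ${\rm C}^*_r\Gamma\to\cN'$. Now apply Lemma \ref{lem:min} and Proposition \ref{prop:hypertrace}.
\end{proof}

\begin{rem}\label{rem:DP}
The same method shows that a tracial von Neumann algebra $M$ which is biexact in the sense of \cite{DP23} is completely solid. We use the notation of that paper. Take $\cL=L^2\cM\ominus L^2\cP$ and $N=M$. For $\xi,\zeta\in\cL$, the functional $T\mapsto\langle T_\cL\xi,\zeta\rangle$ vanishes on compact operators. It is normal for the $M$-bimodule and the $JMJ$-bimodule structures, so it is continuous in the $M$-topology and in the $JMJ$-topology, and it vanishes on $\mathbb K^{\infty,1}(M)$. Hence $T\mapsto T_\cL$ maps $\mathbb S(M)$ into $\cN'$. The $M$-nuclearity of $M\subset\mathbb S(M)$ then makes $M\to\cN'$ weakly nuclear. By \cite[Theorem 3.8.5]{BO08}, Proposition \ref{prop:hypertrace} applies.
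\end{rem}

\section{The Expander Theorem}

Fix a nonempty finite symmetric set $S\subset\Gamma\times\Gamma$. Call a nonempty finite set $K\subset\Gamma$ an \emph{$(F,\eps)$-expander} if $\partial_1\xi\geq\eps\|\xi\|$ for all $\xi:K\to\ell^1(F)_+$. We first show that expanders are the only obstruction to the existence of almost equivariant maps into $\Prob(F)$. It is important that $\eps$ does not depend on $F$.

\begin{lem}\label{lem:localglobal}
For every $\delta>0$ there is $\eps>0$, depending only on $\delta$ and $|S|$, with the following property. If $F\subset\Gamma$ is finite and nonempty and $X\subset\Gamma$ contains no $(F,\eps)$-expander, then there is $\mu:X\to\Prob(F)$ such that $\|\mu(gx)-g_1\mu(x)\|_1\leq\delta$ whenever $g\in S$ and $x,gx\in X$.
\end{lem}

\begin{proof}
Put $d=|S|$ and $\lambda=2d$. Choose an integer $N\geq8d/\delta$ and set $\eps=\delta/(24\lambda^N)$. For $L\subset K$, let $b_K(L)$ be the number of pairs $(x,g)\in E(K)$ such that exactly one of $x$ and $gx$ lies in $L$.

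\medskip
\noindent{\bf Step 1.} \emph{For every nonempty finite $K\subset X$ there are a nonempty $L\subset K$ and $\nu:L\to\Prob(F)$ with $\partial_1\nu+b_K(L)\leq3\eps|L|$.}

Since $K$ is not an expander, there is $\xi:K\to\ell^1(F)_+$ with $\partial_1\xi<\eps\|\xi\|$. Put $m(x)=\|\xi(x)\|_1$, and put $\nu(x)=\xi(x)/m(x)$ when $m(x)>0$. Let $(x,g)\in E(K)$ and write $\kappa=\|\xi(gx)-g_1\xi(x)\|_1$. Then $|m(gx)-m(x)|\leq\kappa$. If $m(x)$ and $m(gx)$ are both positive, it follows that
\[
\min\{m(x),m(gx)\}\,\|\nu(gx)-g_1\nu(x)\|_1\leq2\kappa .
\]
With $L_r=\{x\in K\mid m(x)>r\}$, we therefore have
\[
\int_0^\infty\big(\partial_1(\nu|_{L_r})+b_K(L_r)\big)\,dr\leq3\,\partial_1\xi<3\eps\int_0^\infty|L_r|\,dr .
\]
Some nonempty $L_r$ satisfies the required inequality.

\medskip
\noindent{\bf Step 2.} \emph{For every finite $K\subset X$ there is $\nu:K\to\Prob(F)$ with $\partial_1\nu\leq6\eps|K|$.}

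Apply Step 1, remove $L$ from $K$, and repeat until nothing is left. Define $\nu$ piece by piece. A pair $(x,g)\in E(K)$ joining two different pieces contributes at most $2$ to $\partial_1\nu$, and it is counted in the boundary term of whichever piece was removed first. Summing over the pieces gives the estimate.

\medskip
\noindent{\bf Step 3.} \emph{For every finite $K\subset X$ and $p\in\Prob(K)$ there is $\nu:K\to\Prob(F)$ with}
\begin{equation}\label{eq:weighted}
\sum_{(x,g)\in E(K)}p(x)\,\|\nu(gx)-g_1\nu(x)\|_1\leq\delta .
\end{equation}

Join $x$ to $gx$ for each $(x,g)\in E(K)$. This makes $K$ a graph of degree at most $d$. Define
\[
m(x)=\sum_{y\in K}p(y)\lambda^{-\operatorname{dist}(x,y)},
\]
with the convention $\lambda^{-\infty}=0$. Then $p\leq m$ and $\sum_xm(x)\leq\sum_{k\geq0}d^k\lambda^{-k}=2$. Moreover $m(gx)\leq\lambda m(x)$ for all $(x,g)\in E(K)$. The zero set of $m$ is a union of components on which $p$ vanishes, so we may discard it.

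Let $j(x)=\lfloor\log_\lambda m(x)\rfloor$. At adjacent vertices the values of $j$ differ by at most $1$. For $i\in\{0,\dots,N-1\}$, partition $K$ into blocks according to the value of $\lfloor(j(x)-i)/N\rfloor$. A given pair $(x,g)$ joins two different blocks for at most one value of $i$. Since $\sum_{(x,g)\in E(K)}m(x)\leq2d$, we can choose $i$ so that the pairs joining different blocks have total weight $\sum m(x)\leq2d/N$.

On each block $B$, define $\nu$ by Step 2. As $\max_Bm\leq\lambda^N\min_Bm$, we get
\[
\sum_{(x,g)\in E(B)}m(x)\,\|\nu(gx)-g_1\nu(x)\|_1\leq6\eps|B|\max_Bm\leq6\eps\lambda^N\sum_{x\in B}m(x).
\]
So the left side of \eqref{eq:weighted} is at most $4d/N+12\eps\lambda^N\leq\delta$.

\medskip
To finish, note that the left side of \eqref{eq:weighted} is continuous and convex in $\nu\in\Prob(F)^K$ and affine in $p$. By the minimax theorem, a single $\nu$ satisfies \eqref{eq:weighted} for all $p$. Taking point masses gives $\|\nu(gx)-g_1\nu(x)\|_1\leq\delta$ for every $(x,g)\in E(K)$. This holds for each finite $K\subset X$, and compactness of $\Prob(F)^X$ yields $\mu$.
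\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expander}]
(1) Suppose that $\Gamma$ is not exact. Choose a finite symmetric $S_0\subset\Gamma$ and $\delta>0$ for which \eqref{eq:exact} has no solution $(F,\eta)$. Let $S=S_0\times\{e\}$, and take $\eps$ from Lemma \ref{lem:localglobal}. That lemma, applied to $X=\Gamma$, shows that an $(F,\eps)$-expander exists for every $F$.

(2) Suppose that $\Gamma$ is exact but not biexact relative to $\cG$. By Lemmas \ref{lem:criterion} and \ref{lem:localglobal}, there are $S$ and $\eps_0>0$ such that $\Gamma\setminus Y$ contains an $(F,\eps_0)$-expander for every finite $F$ and every small $Y$. By exactness, choose a finite set $F_0$ and $\eta:\Gamma\to\Prob(F_0)$ with
\[
\|\eta(g_1x)-g_1\eta(x)\|_1\leq\frac{\eps_0}{2|S|}\qquad(g\in S,\ x\in\Gamma).
\]
We claim that every $(F_0,\eps_0)$-expander $K$ satisfies the conclusion with $\eps=\eps_0/2$.

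Let $\xi:K\to\ell^1(\Gamma)_+$, and define $\xi_1,\xi_2:K\to\ell^1(F_0)_+$ by
\[
\xi_1(x)=\sum_{h\in\Gamma}\xi(x)(h)\,\eta(h),\qquad\xi_2(x)=\sum_{h\in\Gamma}\xi(x)(h)\,\eta(xh).
\]
Then $\|\xi_i\|=\|\xi\|$. For $(x,g)\in E(K)$, substitute $g_ih$ for $h$ and use $(gx)g_2h=g_1xh$ to get
\[
\xi_1(gx)=\sum_h\xi(gx)(g_1h)\,\eta(g_1h),\qquad\xi_2(gx)=\sum_h\xi(gx)(g_2h)\,\eta(g_1xh).
\]
It follows that for $i=1,2$,
\[
\|\xi_i(gx)-g_1\xi_i(x)\|_1\leq\|\xi(gx)-g_i\xi(x)\|_1+\frac{\eps_0}{2|S|}\|\xi(x)\|_1 .
\]
Summing over $E(K)$ gives $\eps_0\|\xi\|\leq\partial_1\xi_i\leq\partial_i\xi+\frac{\eps_0}2\|\xi\|$, which proves the claim.
\end{proof}

\section{Proofs of main theorems}

We now pass from finite subsets of $\Gamma$ to matrices over $\C\Gamma$. Let $M=L\Gamma$, let $S\subset\Gamma\times\Gamma$ be finite and symmetric, and let $(K_n)_n$ be a sequence of nonempty finite subsets of $\Gamma$. Denote by $\M_{K_n}$ the algebra of matrices indexed by $K_n$, with matrix units $e_{x,y}$, and put $\cB_0=\prod_\omega\M_{K_n}$. Choosing unital embeddings $\M_2\otimes\M_{K_n}\subset R$, we get
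\[
\cB_0=1\otimes\cB_0\subset\M_2\otimes\cB_0\subset\cB .
\]
For $g\in S$ and $i=1,2$, define
\[
v_g=\Big(\sum_{x:\,(x,g)\in E(K_n)}e_{gx,x}\Big)_n\in\cB_0,\qquad a_g^{(i)}=v_g\otimes u_{g_i}\in\cP_0 ,
\]
and let $W\in\cM$ be the unitary represented by $W_n=\sum_{x\in K_n}e_{x,x}\otimes u_x$. Since $u_{gx}u_{g_2}u_x^*=u_{g_1}$, we have
\begin{equation}\label{eq:conj}
Wa_g^{(2)}W^*=a_g^{(1)}\qquad(g\in S).
\end{equation}

\begin{lem}\label{lem:nostate}
Fix $i\in\{1,2\}$ and $\eps>0$. Suppose that for every finite $F\subset\Gamma$ and all large $n$, we have $\partial_i\xi\geq\eps\|\xi\|$ for all $\xi:K_n\to\ell^1(F)_+$. If $\varphi$ is a positive functional on $\cB_0\ovt\B(\ell^2\Gamma)$ with $\varphi(a_g^{(i)}T)=\varphi(Ta_g^{(i)})$ for all $T$ and all $g\in S$, then $\varphi=0$.
\end{lem}

\begin{proof}
Suppose instead that $\varphi$ is a state, and write $a_g=a_g^{(i)}$. Let $\cD\subset\cB_0$ be the ultraproduct of the diagonal subalgebras. Equip $\cA=\cD\ovt\ell^\infty\Gamma$ with the product of $\tau$ and the counting measure. Both $a_g\cA a_g^*$ and $a_g^*\cA a_g$ are contained in $\cA$, and $p_g=a_ga_g^*$ is a projection in $\cD$. The hypothesis on $\varphi$ gives
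\[
\varphi(a_g^*fa_g)=\varphi(p_gf)\qquad(f\in\cA,\ g\in S).
\]

The finitely supported functions $\zeta:\Gamma\to\cD_+$ with $\|\zeta\|_1=1$ form a convex set of normal states on $\cA$, and this set is weak$^*$ dense in the state space. Along a net of them converging to $\varphi|_\cA$, each element $a_g\zeta a_g^*-p_g\zeta$ tends to $0$ weakly in $L^1(\cA)$. By Mazur's theorem there is such a $\zeta$, supported on some finite set $F$, with
\[
\sum_{g\in S}\|a_g\zeta a_g^*-p_g\zeta\|_1<\eps .
\]

For $h\in F$, represent $\zeta(h)$ by a bounded sequence $\big(\sum_x\xi_n(x)(h)\,e_{x,x}\big)_n$ with nonnegative entries. This defines maps $\xi_n:K_n\to\ell^1(F)_+$. At the $n$th level, $a_g\zeta a_g^*-p_g\zeta$ takes the value $g_i\xi_n(x)-\xi_n(gx)$ at the point $gx$ for each $(x,g)\in E(K_n)$, and it vanishes at all other points. Therefore
\[
\sum_{g\in S}\|a_g\zeta a_g^*-p_g\zeta\|_1=\lim_{n\to\omega}\frac{\partial_i\xi_n}{|K_n|}\geq\eps\lim_{n\to\omega}\frac{\|\xi_n\|}{|K_n|}=\eps ,
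\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Suppose that $\Gamma$ is exact. In Proposition \ref{prop:hypertrace} take $\tilde M=M$, $N=\C$ and $\cL=L^2\cM$. The u.c.p.\ map $T\mapsto T_\cL$ sends $\B(\ell^2\Gamma)$ into $\cN'$ and extends the left action. Hence ${\rm C}^*_r\Gamma\to\cN'$ is nuclear, and the conclusion follows from Lemma \ref{lem:min} and Proposition \ref{prop:hypertrace}.

Suppose that $\Gamma$ is not exact. Then it is not biexact relative to any family. Let $F_n$ be finite sets increasing to $\Gamma$, and take $S$, $\eps$ and sets $K_n$ corresponding to $F_n$ from Theorem \ref{thm:expander}(1). Here $g_2=e$ for all $g\in S$, so \eqref{eq:conj} reads
\begin{equation}\label{eq:nonexact}
a_g^{(1)}=Wv_gW^*\in\cP_0\cap W\cB W^* .
\end{equation}
By Lemma \ref{lem:nostate}, no state on $\cB\ovt\B(\ell^2\Gamma)$ is central for these elements.
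\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
The implication (1)$\Rightarrow$(2) is Proposition \ref{prop:forward}. The implication (2)$\Rightarrow$(3) holds because $\{w\}'\cap\cP_0\subset\cP_0\cap w\cP w^*$.

For (3)$\Rightarrow$(1), assume that $\Gamma$ is not biexact relative to $\cG$. We will find a unitary $w$ satisfying \eqref{eq:escape} such that $\{w\}'\cap\cP_0$ has no central state on $\cB\ovt\B(\ell^2\Gamma)$.

\medskip
\noindent{\bf Case 1: $\Gamma$ is not exact.} Take $S$ and $K_n$ as in the preceding proof. The set $\bigcup_{x\in K_n}x^{-1}Y_nx$ is small, so we can choose $t_n\in\Gamma$ outside it. Put
\[
w_n=W_n(1\otimes u_{t_n})W_n^*=\sum_{x\in K_n}e_{x,x}\otimes u_{xt_nx^{-1}} .
\]
Then $(1\otimes P_{Y_n})w_n=0$, so the unitary $w=(w_n)_n$ satisfies \eqref{eq:escape}. By \eqref{eq:nonexact} it commutes with every $a_g^{(1)}$. Lemma \ref{lem:nostate} shows that there is no central state.

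\medskip
\noindent{\bf Case 2: $\Gamma$ is exact.} Take $S$, $\eps$ and $K_n\subset\Gamma\setminus Y_n$ from Theorem \ref{thm:expander}(2). Using the inclusion $\M_2\otimes\cB_0\subset\cB$, put
\[
w=\begin{pmatrix}0&W\\W^*&0\end{pmatrix}\in\cM,\qquad
c_g=\begin{pmatrix}a_g^{(1)}&0\\0&a_g^{(2)}\end{pmatrix}\in\cP_0\qquad(g\in S).
\]
The Fourier support of $w_n$ is $K_n\cup K_n^{-1}$, which is disjoint from $Y_n$. So the unitary $w$ satisfies \eqref{eq:escape}. By \eqref{eq:conj}, it commutes with every $c_g$.

Suppose that $\varphi$ is a state on $\cB\ovt\B(\ell^2\Gamma)$ that is central for all the $c_g$. Restrict it to the two diagonal corners of $\M_2\otimes(\cB_0\ovt\B(\ell^2\Gamma))$. This gives positive functionals $\varphi_1,\varphi_2$ on $\cB_0\ovt\B(\ell^2\Gamma)$ with $\varphi_1(1)+\varphi_2(1)=1$, and $\varphi_i$ is central for the elements $a_g^{(i)}$. By Lemma \ref{lem:nostate} both are zero, which is impossible.
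\end{proof}

\begin{rem}
In both cases the obstruction lives in the algebras $\M_k(\C\Gamma)$. The commutation relations hold exactly for each $n$, and the ultrapower serves only to express the uniformity in $k$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:relative} with $\cG=\{\{e\}\}$, and recall from Section \ref{sec:ultra} that a unitary $w$ escapes $\C$ exactly when $E_\cP(w)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:relhyp}]
If the $\Lambda_i$ are exact, then $\Gamma$ is biexact relative to them, by \cite[Proposition 15.3.12]{BO08} for free products and by \cite[Theorem 3.14]{CTY26} for relatively hyperbolic groups. Conversely, relative biexactness includes exactness of $\Gamma$, which passes to subgroups. Now apply Theorem \ref{thm:relative}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:embed}]
Combine Lemma \ref{lem:hereditary} with Theorem \ref{thm:main}.
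\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:q}]
Let $H=\ell^2$ and $\tilde H=H\oplus H_1\oplus H_2\oplus\cdots$, where each $H_i$ is a copy of $H$ with basis $(e^i_m)_{m\geq1}$. Put $M=M_q(H)$ and $\tilde M=M_q(\tilde H)$. Let $Q_k$ be the projection of $\cF_q(\tilde H)$ onto the tensors of degree less than $k$, and let $\cL\subset L^2\tilde\cM$ be the space of vectors annihilated by every $Q_k^\omega$. The operators $s(e)$ and $Js(e)J$ change the degree by one, so $\cL$ is a $\cP$-$\cP$-subbimodule. Define $\cN$ as in Proposition \ref{prop:hypertrace} with $N=M$.

Let $T$ be a $*$-monomial in the operators $\ell(e)$, $e\in H$, and let $f\in H$. By \eqref{eq:qcomm}, $\|[T,Js(f)J](1-Q_k)\|\to0$ as $k\to\infty$, and hence $[T,Js(f)J]_\cL=0$. So $T\mapsto T_\cL$ maps the nuclear C$^*$-algebra $D$ of Lemma \ref{lem:toeplitz} into $\cN'$. The algebra ${\rm C}^*(s(e)\mid e\in H)\subset D$ is exact and weakly dense in $M$. By Lemma \ref{lem:min}, the hypothesis of Proposition \ref{prop:hypertrace} holds.

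Now let $w=(w_n)_n\in\cM$ be given by a sequence of unitaries, with $E_\cP(w)=0$. By weak$^*$ compactness of the state space, it suffices to treat a finite subset $C\subset\{w\}'\cap\cP_0$. By Proposition \ref{prop:hypertrace}, it is then enough to find a unitary in $\cL$ that commutes with $C$.

For $i,j\geq1$, define an isometry $V_{i,j}:H\to H\oplus H_i$ by
\[
V_{i,j}e_m=\exp(-m/j)\,e_m+(1-\exp(-2m/j))^{1/2}\,e_m^i ,
\]
and put $\alpha_{i,j}=\Phi(V_{i,j})$. As $j\to\infty$, we have $\|\alpha_{i,j}(x)-x\|_2\to0$ for each $x\in M$. The map $\phi_j=E_M\circ\alpha_{i,j}$ does not depend on $i$. It multiplies $e_{m_1}\otimes\dots\otimes e_{m_k}$ by $\exp(-(m_1+\dots+m_k)/j)$, so it is compact on $L^2M$. Thus $\lim_\omega\|(\id\otimes\phi_j)(w_n)\|_2=0$ for each $j$. By the diagonal principle there are $j_n\to\infty$ along $\omega$ such that
\begin{equation}\label{eq:centered}
\lim_{n\to\omega}\|(\id\otimes\phi_{j_n})(w_n)\|_2=0 .
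\end{equation}
The sequence $(\id\otimes\alpha_{i,j_n})_n$ defines a $*$-homomorphism $\alpha_i:\cM\to\tilde\cM$ that is the identity on $\cB$ and on $M$, and hence on $\cP_0$. So $y_k=\alpha_1(w)\cdots\alpha_k(w)$ is a unitary commuting with $C$.

We claim that $Q_k^\omega y_k=0$. By \eqref{eq:centered}, $\alpha_i(w)$ is represented by a bounded sequence $z_{i,n}\in R\ovt M_q(H\oplus H_i)$ with $(\id\otimes E_M)(z_{i,n})=0$. Let $E_i$ be the conditional expectation onto $M_q(\tilde H\ominus H_i)$. It agrees with $E_M$ on $M_q(H\oplus H_i)$, and $z_{l,n}$ lies in the range of $\id\otimes E_i$ for $l\neq i$. Hence
\[
(\id\otimes E_i)(z_{1,n}\cdots z_{k,n})=0\qquad(1\leq i\leq k).
\]
A tensor product of fewer than $k$ basis vectors of $\tilde H$ involves no vector from $H_i$ for some $i\leq k$, and it then lies in the range of $E_i$. It follows that $(1\otimes Q_k)(z_{1,n}\cdots z_{k,n})=0$, which proves the claim.

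Finally, represent each $y_k$ by unitaries $y_{k,n}$ and each $c\in C$ by a bounded sequence $(c_n)_n$. Apply the diagonal principle to
\[
\eps_{k,n}=\|(1\otimes Q_k)y_{k,n}\|_2+\sum_{c\in C}\|[y_{k,n},c_n]\|_2 .
\]
The resulting unitary $(y_{k_n,n})_n$ belongs to $\cL$ and commutes with $C$.
\end{proof}

\end{document}
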